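\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Nm}{\mathrm N}
\newcommand{\f}{\mathfrak}
\newcommand{\s}{\mathscr}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{An asymptotic formula in Serre's problem for conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N(\pi,B)$ count the soluble fibres of height at most $B$ in a non-singular conic bundle $\pi:X\to\PP^1_\Q$ with $n$ non-split fibres. Sofos found the order of magnitude of $N(\pi,B)$ when $\pi$ has rank at most $3$. For all such bundles we prove that
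\[
N(\pi,B)=(c(\pi)+o(1))B^2(\log B)^{-n/2},
\]
with the constant predicted by Loughran, Rome and Sofos. We prove the same formula in arbitrarily large rank, provided that the non-split fibres lie over rational points and at most one quadratic point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Serre \cite{Se} showed that in a family of conics over $\Q$ the members with a rational point usually have density zero, and he asked whether his upper bound for their number is sharp. Hooley \cite{Ho} and Guo \cite{Gu} gave a positive answer for diagonal plane conics. The question was extended to other fibrations by Loughran \cite{Lo} and by Loughran and Smeets \cite{LS}. It was then sharpened to a conjectural asymptotic formula by Loughran, Rome and Sofos \cite{LRS}.

We study a non-singular conic bundle $\pi:X\to\PP^1_\Q$ and the function
\[
N(\pi,B):=\#\{x\in\PP^1(\Q):H(x)\le B,\ \pi^{-1}(x)(\Q)\neq\emptyset\},
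\]
where $H$ is the Weil height. Suppose that the non-split fibres lie over the closed points $\f m_1,\dots,\f m_n$, with residue fields $K_i$ of degree $d_i$. The \emph{rank} of $\pi$ is $r(\pi)=\sum d_i$. Serre's bound is $N(\pi,B)\ll B^2(\log B)^{-n/2}$.

Assuming that some smooth fibre has a rational point, Sofos \cite{So} proved the matching lower bound for $r(\pi)\le3$. Loughran and Matthiesen \cite{LM} proved it when every $d_i$ equals $1$, by way of an asymptotic formula for multiplicative functions at linear forms. Less is known about asymptotics once some $d_i$ exceeds $1$. Loughran \cite{Lo} used the structure of a toric variety to treat the case $n=1$, $d_1=2$. The formula of Destagnol, Lyczak and Sofos \cite{DLS} allows higher degrees, but needs a base of large dimension. For one imaginary quadratic point together with rational points, Achenjang and Woo \cite{AW} have recently obtained qualitative results on the Brauer--Manin obstruction.

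To state our result, let $K_i(\sqrt{\delta_i})$ be the field of definition of the two lines above $\f m_i$, and choose a non-zero linear form $\ell_i\in\s O_{K_i}[s,t]$ vanishing at $\f m_i$. For a place $v$ of $\Q$ and $x\in\Q_v^2$ define a product of Hilbert symbols by
\[
\epsilon_{i,v}(x):=\prod_{u\mid v}(\delta_i,\ell_i(x))_u ,
\]
where $u$ runs over places of $K_i$. Let $\Omega_\infty$ be the set of $x\in[-1,1]^2$ whose fibre has a real point, and let $\Omega_p$ be the set of primitive $x\in\Z_p^2$ whose fibre has a $\Q_p$-point. For $I\subset\{1,\dots,n\}$ put
\[
\sigma_v(I):=\int_{\Omega_v}\prod_{i\in I}\epsilon_{i,v}(x)\,\mathrm dx .
\]
Let $\s I$ be the set of those $I$ for which $\prod_{i\in I}\Nm_{K_i/\Q}(\delta_i)$ is a square, and define
\begin{equation}\label{const}
c(\pi):=\frac{1}{2\,\Gamma(\frac12)^n\sqrt{d_1\cdots d_n}}
\sum_{I\in\s I}\sigma_\infty(I)\prod_p\frac{\sigma_p(I)}{(1-1/p)^{n/2}},
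\end{equation}
with the primes taken in increasing order.

\begin{theorem}\label{main}
Let $\pi:X\to\PP^1_\Q$ be a non-singular conic bundle. Assume that either
\begin{enumerate}
\item[(a)] $r(\pi)\le3$, or
\item[(b)] every $d_i$ is at most $2$, and at most one of them equals $2$.
\end{enumerate}
Then, as $B\to\infty$,
\[
N(\pi,B)=(c(\pi)+o(1))\frac{B^2}{(\log B)^{n/2}} .
\]
Moreover, $c(\pi)>0$ if and only if some smooth fibre has a rational point.
\end{theorem}

The constant is that of \cite[Conj.~3.8]{LRS}. Indeed, Faddeev's exact sequence identifies $\s I$ with the subordinate Brauer group modulo constants. The sum over $I$ is the order of this group times the Tamagawa volume of the soluble adelic points orthogonal to it, and the $d_i$ account for the modified Fujita invariants.

Case (a) contains every smooth pencil of conics $sQ_0+tQ_1=0$ in $\PP^1\times\PP^2$, a family singled out as an open case in the introduction of \cite{LRS}. Case (b) contains the surfaces
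\[
y^2-az^2=Q(t)(t-e_1)\cdots(t-e_k)
\]
for every irreducible quadratic $Q$, definite or not, and every $k$. To our knowledge the order of magnitude was not previously known for these surfaces when $k$ is large. The case of rational points alone comes out of the same proof, but its analytic content is already in \cite{LM}. We do not obtain the conjecture for all conic bundles. The first lists of degrees left open are $(2,2)$, $(3,1)$ and $(4)$.

In \S\ref{prel} and \S\ref{red} we use the solubility criterion of \cite{So} and Hilbert reciprocity to reduce the problem to a mean value of multiplicative functions, stated as Theorem~\ref{mean}. Reciprocity shows that each $\ell_i(x)$ has an even number of inert prime factors, and the rest of the proof depends on this fact.

The cubic point is treated in \S\ref{cubic}. The bilinear estimate there follows the method of Heath-Brown \cite{HB} and Heath-Brown and Moroz \cite{HBM}, which was applied to other multiplicative functions by Helfgott \cite{He} and Lachand \cite{La}. We prove it in the form that we need. The parity condition gives the identity \eqref{ident}, all of whose terms can be handled in the manner of Harman's sieve \cite{Ha}.

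In \S\ref{gow} we approximate the functions attached to rational points by the weights of Iwaniec's half-dimensional sieve \cite{Iw}. We deduce that they are Gowers uniform in almost all progressions to moduli far larger than any power of $\log B$; see Matthiesen \cite{Ma} for smaller moduli. In \S\ref{quad} we remove the quadratic point by the method of K\'atai \cite{Ka}. Its use for one quadratic form and several linear forms is due to Frantzikinakis and Host \cite{FH}, while primes in this configuration were counted by Green and Sawhney \cite{GS} and in \cite{AW}. Our functions are supported on sets of density zero, so K\'atai's auxiliary primes have to grow with $B$. This is the reason for the large moduli in \S\ref{gow}.

\begin{notation}
We write $L=\log B$, $[N]=\{1,\dots,N\}$, $\Nm$ for the absolute norm and $\E$ for an average. We put $\Delta_i=\Nm_{K_i/\Q}(\ell_i)\in\Z[s,t]$ and $\Delta=\prod\Delta_i$. The letter $A$ denotes an arbitrarily large constant and $\varepsilon$ an arbitrarily small one. Implied constants may depend on these and on $\pi$. From \S\ref{cubic} onwards they may also depend on the data $w,W,x_0,\s R$ of Theorem~\ref{mean}.
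\end{notation}

\section{Preliminaries}\label{prel}

Let $\chi_i$ be the quadratic character of $K_i(\sqrt{\delta_i})/K_i$. A prime ideal $\f p$ of $K_i$ is called \emph{inert} if $\chi_i(\f p)=-1$. Let $\varrho(p)$ be the number of pairs $(i,\f p)$ with $\f p$ inert of norm $p$. By the prime ideal theorem $\varrho$ has mean value $n/2$. We fix a constant $w_0$ that is large in terms of $\pi$, the $\ell_i$ and the $\delta_i$.

\begin{lemma}\label{detect}
Let $p>w_0$ and let $x\in\Z_p^2$ be primitive. There is at most one pair $(i,\f p)$ with $\f p\mid p$ and $\f p\mid\ell_i(x)$, and then $\Nm\f p=p$. If the fibre above $x$ is smooth, then it has no $\Q_p$-point precisely when this pair exists, $\f p$ is inert and $\nu_{\f p}(\ell_i(x))$ is odd.
\end{lemma}

\begin{proof}
This is \cite[Prop.~3.1]{So}, and we recall the reason. The discriminant of the family is separable modulo $p$, which gives the first claim. If it has valuation $e>0$ at $x$, then the conic is equivalent over $\Z_p$ to $y_0^2-uy_1^2=u'p^ey_2^2$ with units $u,u'$. This is insoluble exactly when $e$ is odd and $u$ is a non-residue. The latter condition says that the two lines of the reduction are conjugate over $\F_p$.
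\end{proof}

In particular,
\begin{equation}\label{triv}
\epsilon_{i,p}(x)=1\quad\text{if $p>w_0$, $x\in\Omega_p$ and the fibre above $x$ is smooth.}
\end{equation}

Now let $w\ge w_0$. Unless we say otherwise, ideals are integral and coprime to all primes $p\le w$. Let $f_i$ be the indicator function of the ideals of $K_i$ with no inert prime factor. For $0\ne\xi\in\s O_{K_i}$ let $[\xi]$ be the part of $(\xi)$ that is coprime to the primes $p\le w$. We write $f_i(\xi)$ and $\chi_i(\xi)$ for the values at $[\xi]$, and we put $f_i(0)=0$. Hilbert reciprocity in $K_i$ gives
\begin{equation}\label{recip}
\chi_i(\ell_i(x))=\epsilon_{i,\infty}(x)\prod_{p\le w}\epsilon_{i,p}(x)
\qquad(x\in\Z^2,\ \Delta(x)\ne0).
\end{equation}

We record three classical facts. First, there are constants $C_i=C_i(w)>0$ such that
\begin{equation}\label{mert}
\prod_{\f p\text{ inert},\ \Nm\f p<z}\Big(1-\frac1{\Nm\f p}\Big)
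=\frac{C_i}{\sqrt{e^\gamma\log z}}\Big(1+O_w\Big(\frac1{\log z}\Big)\Big).
\end{equation}
Secondly, the number of ideals of norm at most $Y$ with a given value of $\chi_i$ is $c_iY+O_w(Y^{1-1/d_i})$, where $c_i=c_i(w)$ is the same for both values. Thirdly, let $Y\asymp B^{d_i}$. By the Selberg--Delange method, the mean of $f_i$ over the ideals of norm at most $Y$ with $\chi_i=1$ is
\begin{equation}\label{landau}
\mu_i\,(1+O_w(1/L)),\qquad\text{where }\ \mu_i:=\frac{2C_i}{\Gamma(\frac12)\sqrt{d_iL}}.
\end{equation}

We shall often use the fundamental lemma \cite[Lem.~6.3]{IK}. For a sieve of bounded dimension by primes below $z$, it provides upper and lower bound weights of level $z^u$, bounded by $1$, whose main terms are $1+O(e^{-u})$ times the expected product. Combinatorial sieve weights involve only the ordering and the sizes of the primes, so we use them for prime ideals as well.

\section{Passing to multiplicative functions}\label{red}

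A \emph{cell} consists of a closed box $\s R\subset[-1,1]^2$ on which $\Delta$ does not vanish and a class $x_0\bmod W$. We require that the prime factors of $W$ are exactly the primes $p\le w$, that $\gcd(x_0,W)=1$, and that for $p\le w$ the $p$-part of $(\ell_i(x))$ and the symbol $\epsilon_{i,p}(x)$ are constant on the class. Put
\[
\s B:=\{x\in\Z^2\cap B\s R:\ x\equiv x_0\bmod W\}.
\]
By \eqref{recip} each $\chi_i(\ell_i(x))$ is constant on $\s B$. We call the cell \emph{even} if all these constants equal $1$. On any other cell $\prod_if_i(\ell_i(x))$ vanishes identically. Let
\[
\tau_p:=1\quad(p\le w),\qquad
\tau_p:=\Big(1-\frac1{p^2}\Big)\Big(1-\frac{\varrho(p)}{p+1}\Big)\quad(p>w).
\]

\begin{theorem}\label{mean}
Assume {\rm(a)} or {\rm(b)}. For every fixed even cell we have
\[
\sum_{\substack{x\in\s B\\ x\ \mathrm{primitive}}}\prod_{i=1}^nf_i(\ell_i(x))\sim
\frac{B^2\vol(\s R)}{W^2}\prod_{i=1}^n\frac{2}{\Gamma(\frac12)\sqrt{d_iL}}\prod_p\frac{\tau_p}{(1-1/p)^{n/2}} .
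\]
\end{theorem}

The only case of (a) outside (b) is $n=1$, $d_1=3$. We treat it in \S\ref{cubic}, and we treat (b) in \S\ref{gow} and \S\ref{quad}.

\begin{proof}[Deduction of Theorem~\ref{main}]
Let $\s S$ be the set of primitive $x\in\Z^2\cap[-B,B]^2$ whose fibre is smooth and soluble, so that $2N(\pi,B)=\#\s S+O(1)$. By Lemma~\ref{detect}, for each $p>w_0$ the set $\s S$ avoids a proportion $\varrho(p)/p+O(p^{-2})$ of the classes modulo $p^2$. Hence, for a fixed box $\s R$ and large $B$, an upper bound sieve shows that any class modulo $q\le B^{1/4}$ contains
\begin{equation}\label{upper}
\ll\vol(\s R)\frac{B^2}{q^2L^{n/2}}\Big(\frac q{\varphi(q)}\Big)^{r(\pi)}
\end{equation}
points of $\s S\cap B\s R$.

We claim that the number of $x\in\s S$ with $p^2\mid\Delta(x)$ for some $p>w$ is $\ll(1/w+o(1))B^2L^{-n/2}$. For $p\le B^{1/8}$ this follows from \eqref{upper}. For larger $p$ we have $p^2\mid\Delta_i(x)$ for some $i$, so $p\ll B^{3/2}$. Then $x$ lies in one of $O(1)$ lattices of index $p^2$, each of which has $O(1+B^2/p^2)$ primitive vectors in $[-B,B]^2$. This proves the claim.

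Apart from these $x$, the Hasse principle and Lemma~\ref{detect} show that a smooth fibre is soluble if and only if it is soluble at $\infty$ and at all $p\le w$, and $\prod_if_i(\ell_i(x))=1$. Local solubility and the symbols $\epsilon_{i,v}$ are locally constant outside a closed set of measure zero. We may therefore exhaust $\Omega_\infty\times\prod_{p\le w}\Omega_p$ by finitely many cells, leaving a remainder that is covered by boxes and residue classes of arbitrarily small total measure. Apply Theorem~\ref{mean} to the even cells and \eqref{upper} to the remainder. We obtain
\[
\frac{\#\s S}{B^2L^{-n/2}}=\frac{J_w}{\Gamma(\frac12)^n\sqrt{d_1\cdots d_n}}\prod_p\frac{\tau_p}{(1-1/p)^{n/2}}+O\Big(\frac1w\Big)+o(1),
\]
where, with $v$ running over $\infty$ and the primes $p\le w$,
\[
J_w:=\int_{\prod_v\Omega_v}\prod_{i=1}^n\Big(1+\prod_v\epsilon_{i,v}(x_v)\Big)\mathrm dx
=\sum_{I\subset\{1,\dots,n\}}\prod_v\sigma_v(I).
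\]

If $I\notin\s I$, then $D=\prod_{i\in I}\Nm_{K_i/\Q}(\delta_i)$ is not a square, so there are $p\le w_0$ and $u\in\Z_p^*$ with $(D,u)_p=-1$. The substitution $x\mapsto ux$ multiplies $\prod_{i\in I}\epsilon_{i,p}(x)$ by $(D,u)_p$, and therefore $\sigma_p(I)=0$. For $p>w$, Lemma~\ref{detect} and \eqref{triv} give $\sigma_p(I)=\vol(\Omega_p)=\tau_p(1+O(p^{-2}))$. Letting $B\to\infty$ and then $w\to\infty$ proves the asymptotic formula.

By \eqref{triv}, $c(\pi)$ is a positive multiple of $J_{w_0}$. Suppose that a primitive $x$ has a smooth soluble fibre. By \eqref{triv} and reciprocity, the integrand of $J_{w_0}$ equals $2^n$ near $x$, once the real component has been scaled into $(-1,1)^2$. Hence $c(\pi)>0$. The converse follows from the asymptotic formula.
\end{proof}

\section{Evaluation of the cubic sum}\label{cubic}

In this section $n=1$ and $d_1=3$, and we drop the index.

\subsection{A comparison sequence}
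Let $\s A(\f n)$ be the number of primitive $x\in\s B$ with $[\ell(x)]=\f n$. Call $\f n$ \emph{cyclic} if $\s O_K/\f n$ is a cyclic group. By Lemma~\ref{detect}, $\s A$ is supported on cyclic ideals. On $\s B$ we have $(\ell(x))=\f w[\ell(x)]$ with a fixed ideal $\f w$.

For $p>w$ let $P_p(\f b)$ be the probability that $(\ell(x))$ has $p$-part $\f b$, where $x$ is a random primitive vector in $\Z_p^2$. Writing $\f n_p$ for the $p$-part of $\f n$, put
\[
h(\f n):=\prod_{p>w}\Nm\f n_p\frac{P_p(\f n_p)}{P_p((1))},\qquad
g(\f d):=\prod_{p>w}\ \sum_{\f b:\ \f d_p\mid\f b}P_p(\f b).
\]
Both functions vanish off the cyclic ideals. On cyclic ideals
\[
h(\f n)=\prod_{p\mid\Nm\f n}\frac{p-1}{p+1-r_p},\qquad g(\f d)=\frac1{\Nm\f d}\prod_{p\mid\Nm\f d}\frac p{p+1},
\]
where $r_p$ is the number of prime ideals of norm $p$.

Let $\phi$ be the density of the image of Lebesgue measure on $B\s R$ under $|\Delta|/\Nm\f w$. In polar coordinates one sees that $\phi(T)$ is $T^{-1/3}$ times an integral of indicator functions of intervals. So $\phi$ is supported on $T\asymp B^3$, and its size and total variation are $O(1/B)$. Put $\kappa_0=W^{-2}\prod_{p>w}(1-p^{-2})$ and
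\[
\s M(\f n):=\kappa\,h(\f n)(1+\chi(\f n))\phi(\Nm\f n),
\]
where the constant $\kappa$ is chosen so that $\kappa\sum_{\Nm\f n\le Y}h(\f n)\sim\kappa_0Y$.

The Euler factors at $1$ of $fh$ and of $h$ are in the ratio $1-\varrho(p)/(p+1)$. Hence the Selberg--Delange method shows that $\sum f\s M$ is asymptotic to the main term of Theorem~\ref{mean}. With $\s E=\s A-\s M$, it remains to prove that
\begin{equation}\label{goal}
\sum_{\f n}f(\f n)\s E(\f n)=o(B^2L^{-1/2}).
\end{equation}

\begin{lemma}[Level of distribution]\label{typeI}
For $\s C\in\{\s A,\s M\}$ and $D\le B^2$ we have
\[
\sum_{\Nm\f d\le D}\sup_J\Big|\sum_{\f d\mid\f n,\ \Nm\f n\in J}\s C(\f n)-\kappa_0g(\f d)\int_J\phi\Big|\ll B^{1+\varepsilon}D^{1/2},
\]
where $J$ runs over intervals.
\end{lemma}

\begin{proof}
Only cyclic $\f d$ contribute. For $\s A$ we follow Daniel \cite{Da}. The condition $\f d\mid\ell(x)$ defines a lattice $s\equiv\xi t\bmod\Nm\f d$. Let $v$ be a shortest non-zero vector in it. Counting primitive lattice points by M\"obius inversion, as in \cite[Lem.~5.3]{So}, gives the main term with an error $O(B^{1+\varepsilon}/|v|)$. We have $|v|\ll D^{1/2}$, and each $v$ arises from $O(B^\varepsilon)$ ideals because $\f d\mid\ell(v)\ne0$. Summing over $v$ gives the bound.

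For $\s M$, write $\f m\mapsto h(\f d\f m)$ as $1*h_{\f d}$. The Euler product gives
\begin{equation}\label{hprime}
\sum_{\f e}|h_{\f d}(\f e)|\,\Nm\f e^{-2/3}\ll\Nm\f d^{\varepsilon}.
\end{equation}
Counting ideals and summing by parts, we obtain the main term with an error $O(B^{1+\varepsilon}\Nm\f d^{-2/3})$.
\end{proof}

\subsection{Orthogonal vectors}

\begin{proposition}\label{bil}
Fix $\eta>0$, and let $UV=B$ with $U/V\ge B^\eta$ and $V^2/U\ge B^\eta$. Let $a,b:\Z^3\to\R$ be bounded, and supported on primitive vectors of length $\asymp U$ and $\asymp V$ respectively. Suppose that for every $A$ the sum of $b$ over any box and any class modulo $q\le L^A$ is $O(V^3L^{-A})$. Then for every $A$ we have
\[
\sum_{\alpha\cdot\beta=0}a(\alpha)b(\beta)\ll B^2L^{-A}.
\]
\end{proposition}

\begin{proof}
We first note that
\begin{equation}\label{flag}
\#\{(\alpha,\beta):0<|\alpha|\le T_1,\ 0<|\beta|\le T_2,\ \alpha\cdot\beta=0\}\ll T_1^2T_2^2 .
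\end{equation}
Indeed, if $T_2\le T_1$ and $\beta$ is a multiple of the primitive vector $\beta_0$, then there are $O(T_1^2/|\beta_0|)$ choices of $\alpha$.

Let $\Phi\ge0$ be smooth, even and compactly supported away from $0$, with $\Phi(\alpha/U)\ge1$ on the support of $a$. By Cauchy's inequality it suffices to prove that
\[
\Sigma:=\sum_{\alpha\ \mathrm{primitive}}\Phi(\alpha/U)\Big(\sum_{\beta\cdot\alpha=0}b(\beta)\Big)^2\ll UV^4L^{-A}.
\]
Expand the square. The terms $\beta'=\pm\beta$ contribute $O(U^2V^2)$ by \eqref{flag}, which is acceptable. In the other terms $\alpha=\pm(\beta\wedge\beta')/d$, where $d$ is the content of $\beta\wedge\beta'$. They therefore contribute
\[
2\sum_{d\ll D}\sum_{k\ge1}\mu(k)\sum_{dk\mid\beta\wedge\beta'}b(\beta)b(\beta')\,\Phi\Big(\frac{\beta\wedge\beta'}{dU}\Big),\qquad D:=V^2/U .
\]
The vectors $\beta$ and $(\beta\wedge\beta')/(dk)$ are orthogonal, and they determine $\beta'$ up to $O(1)$ choices. By \eqref{flag} the inner sum has $O(U^2V^2/k^2)$ non-zero terms. Since $DU^2V^2=UV^4$, we may restrict to $k\le L^A$ and $d\ge DL^{-A}$. By the same count we may split $\beta$ and $\beta'$ into cubes of side $VL^{-2A}$ and, for each $d$, replace $\Phi$ by a constant on each pair of cubes. It now suffices to show, for every $A'$, that
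\begin{equation}\label{bdh}
\sum_{Q<q\le2Q}\Big|\sum_{q\mid\beta\wedge\beta'}b_1(\beta)b_2(\beta')\Big|\ll\frac{V^6}{QL^{A'}},
\end{equation}
where $b_1,b_2$ are restrictions of $b$ to cubes and $Q\ll DL^A\le VB^{-\eta/2}$.

As the vectors are primitive, $q\mid\beta\wedge\beta'$ means that $\beta'\equiv\lambda\beta\bmod q$ for a unique unit $\lambda$. Put $\hat b_i(\xi)=\sum b_i(\beta)e^{2\pi\mathrm i\,\xi\cdot\beta}$. By Cauchy's inequality and Parseval's identity, the inner sum in \eqref{bdh} is at most $q^{-2}\sum_i\sum_{r\bmod q}|\hat b_i(r/q)|^2$. Reducing the fractions, we find that the left side of \eqref{bdh} is
\begin{equation}\label{red2}
\ll\frac1Q\sum_{i=1,2}\ \sum_{e\le2Q}\frac1e\sum_{\substack{r\bmod e\\\gcd(r,e)=1}}|\hat b_i(r/e)|^2 .
\end{equation}
The terms with $e\le L^{A'}$ are acceptable by hypothesis.

Now consider the reduced points $r/e$ with $E<e\le2E$, where $E\le V$. If $r/e$ is within $1/V$ of a given such point $r_0/e_0$, then $e_0r-er_0$ has length $O(E^2/V)$ and lies in $\Z r_0+e_0\Z^3$. This lattice has index $e_0^2$ and its successive minima lie in $[1,e_0]$, so it has $O(1+E^2/V)$ vectors of that length. Each of them determines $e$ modulo $e_0$, and hence arises from $O(1)$ points. The large sieve inequality therefore bounds the sum of $|\hat b_i(r/e)|^2$ over $E<e\le 2E$ by $O((1+E^2/V)V^6)$. So this range contributes $O(V^6Q^{-1}(1/E+E/V))$ to \eqref{red2}. Summing over dyadic $E$ with $L^{A'}\ll E\ll Q$ proves \eqref{bdh}.
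\end{proof}

\subsection{Bilinear sums over ideals}

\begin{proposition}\label{typeII}
Fix $\eta>0$ and let $B^{1+\eta}\le Y\le B^{3/2-\eta}$. Let each of $\s Q_1,\dots,\s Q_j$ be the set of inert primes with norm in some subinterval of $[B^\eta,\infty)$, and let $b$ be the restriction of $\one_{\s Q_1}*\cdots*\one_{\s Q_j}$ to $Y<\Nm\f c\le2Y$. Then, for every bounded real function $a$,
\[
\sum_{\f a,\f c}a(\f a)b(\f c)\s E(\f a\f c)\ll_\eta B^2L^{-A}.
\]
\end{proposition}

\begin{proof}
Put $z_1=\exp(L^{1/2})$, and call an ideal \emph{rough} if its norm has no prime factor below $z_1$. Let $\theta^-\le\one_{\rm rough}\le\theta^+$ be given by the fundamental lemma with level $B^{\eta/2}$. Then, for some $c>0$,
\begin{equation}\label{fl}
\sum_{\Nm\f c\le2Y}(\theta^+-\theta^-)(\f c)\ll Y\exp(-cL^{1/2}).
\end{equation}
Cut $(Y,2Y]$ into $\lceil\exp(L^{1/4})\rceil$ equal intervals, and sort the rough ideals with norm in $(Y,2Y]$ into groups according to the interval and the value of $\chi$. Define $b^\sharp$ on each group as the mean of $b$ over that group, and as $0$ elsewhere. Put $u=b-b^\sharp$. All three functions are bounded and supported on rough ideals.

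\emph{Step 1: the contribution of $b^\sharp$.} If $\s E(\f a\f c)\ne0$ then $\chi(\f c)=\chi(\f a)$. So for fixed $\f a$ we may regard $b^\sharp$ as $\one_{\rm rough}$ times a bounded step function of $\Nm\f c$ with $B^{o(1)}$ steps. We have $\Nm\f a\ll B^{2-\eta}$. If we replace $\one_{\rm rough}$ by $\theta^+$, then Lemma~\ref{typeI} saves a power of $B$. The cost of the replacement is
\[
\ll\sum_{\f a}\sum_{Y<\Nm\f c\le2Y}(\theta^+-\theta^-)(\f c)\,(\s A+\s M)(\f a\f c).
\]
Here Lemma~\ref{typeI} lets us replace $\s A$ by $\s M$. The result is acceptable by \eqref{fl}, because $\s M\ll L^{O(1)}/B$.

\emph{Step 2: character sums.} Let $\psi$ be a unitary Hecke character whose modulus has norm at most $L^A$ and whose archimedean parameters are at most $L^A$. We claim that for every interval $J$,
\begin{equation}\label{osc}
\sum_{\Nm\f c\in J}u(\f c)\psi(\f c)\ll YL^{-A}.
\end{equation}
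By partial summation we may remove a factor $\Nm\f c^{\mathrm it}$ and assume that $\psi$ is trivial on $\R_{>0}$. If $\psi$ is induced by $1$ or $\chi$, then $u\psi$ has sum zero on each group, and \eqref{osc} follows.

Otherwise $\psi$ and $\psi\chi$ are both non-trivial, and we treat $b$ and $b^\sharp$ separately. For $b$, apply to one prime variable the Siegel--Walfisz theorem for Hecke characters \cite{Mi}. It gives $\sum_{\Nm\f p\le T}\psi(\f p)(1-\chi(\f p))\ll TL^{-A'}$ for every $A'$ and all $T\ge B^\eta$. For $b^\sharp$, use \eqref{fl} to replace $\one_{\rm rough}$ by $\theta^+$. Then apply Landau's bound $\sum_{\Nm\f c\le T}\psi(\f c)\ll L^{O(A)}T^{1-c}$ to $\psi$ and to $\psi\chi$.

\emph{Step 3: $u$ against $\s M$.} Write $h=1*h_{(1)}$. By \eqref{hprime}, the divisors $\f e$ with $\Nm\f e\ge z_1$ contribute $O(B^2Lz_1^{-1/4})$. The remaining $\f e$ are coprime to $\f c$, so they divide $\f a$. For fixed $\f a$, partial summation and \eqref{osc} give
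\[
\sum_{\f c}u(\f c)(1+\chi(\f a\f c))\phi(\Nm\f a\f c)\ll B^{-1}YL^{-A}.
\]
Summing over $\Nm\f a\ll B^3/Y$ and $\f e\mid\f a$, with the weight $|h_{(1)}(\f e)|$, gives $O(B^2L^{-A})$.

\emph{Step 4: $u$ against $\s A$.} We may assume that $a$ is supported on cyclic ideals and that $u$ vanishes on ideals divisible by a rational prime. This does not change the sum, and it changes \eqref{osc} by $O(Y/z_1^2)$. The standard bound $\sum_{0<|x|\ll B}\tau(\Delta(x))^{6}\ll B^2L^{O(1)}$ and Cauchy's inequality show that any set of $O(B^2L^{-A'})$ vectors $x$ contributes $O(B^2L^{O(1)-A'/2})$. We may therefore drop the condition that $x$ is primitive, since $p\mid x$ forces $p\mid\Nm\f c$ and hence $p\ge z_1$.

Put $V=Y^{1/3}$ and $U=B/V$. Fix the ideal class of $\f c$ and an ideal $\f j$ in the inverse class. Choose a smooth function $\Psi\ge0$ on $(K\otimes\R)^*$ that is invariant under $\R_{>0}$, is supported where all conjugates have comparable size, and satisfies $\sum_{\zeta\in\s O_K^*}\Psi(\zeta\beta)=1$. For $\beta\in\f j$ put $b'(\beta)=u(\beta\f j^{-1})\Psi(\beta)$, and for $\alpha\in\f j^{-1}$ put $a'(\alpha)=a(\alpha\f j\f w^{-1})$, where $a$ and $u$ are extended by zero. Our sum becomes
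\[
\sum_{\alpha\beta\in\ell(\s B)}a'(\alpha)b'(\beta).
\]
Here $\beta$ is primitive in $\f j$ and has length $\asymp V$. All conjugates of $\ell(x)$ have size $\asymp B$, so we may assume that $|\alpha|\asymp U$.

The plane $\ell(\Q^2)$ is the kernel of a linear form $\lambda:K\to\Q$, and the pairing $\lambda(\alpha\beta)$ is non-degenerate. Use a basis of $\f j$ for $\beta$ and a suitable multiple of the dual basis for $\alpha$. Then $\lambda(\alpha\beta)=0$ becomes $\alpha\cdot\beta=0$ in $\Z^3$. The content of $\alpha$ is bounded, because $\f a$ is cyclic, so we may fix it and divide it out. The condition that $x=\ell^{-1}(\alpha\beta)$ lies in $x_0+W\Z^2$ depends only on $\alpha$ and $\beta$ modulo a fixed integer. The condition $x\in B\s R$ is removed by splitting $\alpha$ and $\beta$ into cubes of sides $UL^{-A'}$ and $VL^{-A'}$, since the ambiguous pairs of cubes involve only $O(B^2L^{-A'})$ vectors $x$.

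Proposition~\ref{bil} now completes the proof, once we check its hypothesis for $b'$. Take a box and a class $\beta_0\bmod q\f j$ with $q\le L^A$. Since $u$ is supported on rough ideals, we may assume that $\beta_0\f j^{-1}$ is coprime to $q$. Smooth the indicator function of the box at scale $VL^{-A}$, at a cost of $O(V^3L^{-A})$, and multiply it by $\Psi$. Summing this weight over the generators $\beta\equiv\beta_0$ of $\f c\f j$ gives a smooth function of the image of $\f c$ in the id\`ele class group modulo the congruence subgroup of level $q$. This group is the product of $\R$ and a compact Lie group. By Fourier inversion the function is a superposition of Hecke characters modulo $q$ with total weight $L^{O(A)}$, and those with parameters larger than $L^{O(A)}$ are negligible. The hypothesis thus follows from \eqref{osc}.
\end{proof}

\subsection{Using the parity}
We now prove \eqref{goal}. Fix a small $\eta>0$, and call $(\log\Nm\f d)/L$ the \emph{size} of $\f d$. An inert prime is called
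\begin{itemize}
\item \emph{critical} if its size is within $\eta$ of one of $\frac12,\frac34,1,\frac32$;
\item \emph{small} if its size lies in $[\eta^2,\frac12-\eta)$;
\item \emph{large} if its size lies in $(\frac12,\frac32)$ and it is not critical.
\end{itemize}
Let $\omega(\f n)$ be the number of large prime factors of $\f n$, and let $\theta_t$ be the indicator function of the ideals with no inert prime factor of size less than $t$.

Let $\f n$ lie in the support of $\s A+\s M$, so that $\chi(\f n)=1$ and $\f n$ has size $3+o(1)$. Suppose that $\f n$ has no critical factor and no repeated inert factor of size at least $\eta^2$. We claim that
\begin{equation}\label{ident}
f(\f n)=\theta_{1/2-\eta}(\f n)\Big(1-\omega(\f n)+\binom{\omega(\f n)}2-3\binom{\omega(\f n)}4\Big).
\end{equation}
Indeed, if $\theta_{1/2-\eta}(\f n)=1$, then $\f n$ has $0$, $2$ or $4$ inert prime factors. If it has two, then the smaller is large, so $\omega\in\{1,2\}$. If it has four, then all are large, so $\omega=4$. The bracket vanishes for $\omega\in\{1,2,4\}$, and \eqref{ident} follows.

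Both sides of \eqref{ident} are always $O(\theta_{1/2-\eta})$. By Lemma~\ref{typeI} and an upper bound sieve, the ideals with a critical factor therefore contribute
\[
\ll B^2L^{-1/2}\sum_{\f p\ \rm critical}\frac1{\Nm\f p}\ll\eta B^2L^{-1/2}.
\]
The ideals with a repeated prime factor of size at least $\eta^2$ have total weight $O(B^{2-\eta^2/2})$, by the lattice point count of \S\ref{red} for $\s A$ and trivially for $\s M$.

Expand $\theta_{1/2-\eta}$ by inclusion--exclusion over the small primes. Sort the small and the large primes into $O_\eta(1)$ sets, on each of which the size runs over an interval of length at most $\eta^4$. Away from repeated factors, the right side of \eqref{ident} becomes a linear combination of $O_\eta(1)$ functions
\[
T=\theta_{\eta^2}*\one_{\s Q_1}*\cdots*\one_{\s Q_k},\qquad k\le4/\eta^2 ,
\]
each of which is $O_\eta(1)$ on our range. The number of large sets in $T$ is $0$, $1$, $2$ or $4$, and a term with $j$ small sets has coefficient $O(1/j!)$. Let $u_i$ be the left end of the interval belonging to $\s Q_i$. We may assume that $\sum u_i\le3+o(1)$. We claim that one of the following holds:
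\begin{enumerate}
\item[(I)] $\sum u_i\le2-\eta/2$;
\item[(II)] some subsum of the $u_i$ lies in $[1+\eta/2,\ 3/2-\eta/2]$.
\end{enumerate}

Suppose first that there are four large sets, and let $u_1\le u_2$ be the two least of their ends. Then $u_1\le\frac34-\eta$ and
\[
1+2\eta\le u_1+u_2\le u_1+\tfrac13(3-u_1)+o(1)\le\tfrac32-\tfrac\eta2 ,
\]
so (II) holds. It also holds if some $u_i>1$. Otherwise there are at most two large sets, each with $u_i\le1-\eta$. Set one of them aside, if there is one. Start from the other, or from $0$, and add the small $u_i$ one at a time. Each step is at most $\frac12-\eta$. So either we enter the interval in (II), or the total stays below $1+\eta/2$ and (I) holds.

In case (II), a dyadic decomposition and Proposition~\ref{typeII}, with $\eta^2$ in place of $\eta$, give $\sum T\s E\ll_\eta B^2/L$.

In case (I), the product $\f d$ of the $k$ primes has size at most $2-\eta/3$. We sift its multiples by the rational primes $p<B^{\eta^2}$, removing the ideals divisible by an inert prime of norm $p$. For both $\s A$ and $\s M$ this condition has density $\varrho(p)/(p+1)$. Use the fundamental lemma with level $B^{\eta/6}$, and Lemma~\ref{typeI} for the remainders. The main terms cancel, and all terms of type (I) together contribute
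\[
\ll e^{-1/(6\eta)}\frac{B^2}{(\eta^2L)^{1/2}}\exp\Big(\sum_{\f p\ \rm small}\frac1{\Nm\f p}\Big)\ll\frac{e^{-1/(6\eta)}}{\eta^2}\frac{B^2}{L^{1/2}}.
\]
Thus the left side of \eqref{goal} is $O(\eta B^2L^{-1/2})$ for large $B$, with a constant independent of $\eta$. This proves Theorem~\ref{mean} for a cubic point.

\section{Introducing the Gowers norms}\label{gow}

We now assume (b). Relabel the points so that $\ell_1,\dots,\ell_k$ are rational and the quadratic point, if there is one, has index $0$. A function with index $0$ evaluated at $x\in\Z^2$ means its value at $\ell_0(x)$. If there is no quadratic point, then all functions with index $0$, including $\Delta_0$, are taken to be $1$. Put
\[
F_i:=f_i/\mu_i,\qquad y:=L^{1/4},\qquad W_1:=W\prod_{w<p\le y}p .
\]
For a multiple $a$ of $W_1$ let $\Pi_i(a)=\prod(1-1/\Nm\f p)$, the product being over the inert $\f p\mid a$. Let $\theta_{i,a}(\xi)$ equal $1/\Pi_i(a)$ if none of these $\f p$ divides $\xi$, and $0$ otherwise. Our model for $F_i$ is $F_i^\sharp:=\theta_{i,W_1}$.

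We call $a$ \emph{admissible} if $W_1\mid a$ and $\log(a/W_1)\le L^{1/7}$. In that case
\begin{equation}\label{adm}
\log a\ll L^{1/4},\qquad\sum_{p\mid a,\ p>y}\frac1p\ll L^{-1/10},\qquad\Pi_i(a)\sim\Pi_i(W_1)=L^{o(1)} .
\end{equation}

\subsection{The half-dimensional sieve}
Let $D_i=B^{d_i}\exp(-L^{1/2})$, and let $\lambda_i$ be Rosser's upper bound weights of dimension $\frac12$ and level $D_i$ for the inert primes of norm below $D_i^{1/2}$. They are bounded by $1$. For a multiple $a$ of $W_1$ put
\[
T_{i,a}(\xi):=\frac{\Pi_i(a)}{\mu_i}\,\theta_{i,a}(\xi)\sum_{\f d\mid\xi,\ (\f d,a)=1}\lambda_i(\f d),
\]
so that $T_{i,a}\ge F_i$.

\begin{lemma}\label{half}
If $W_1\mid a$ and $\log a\le L^{1/3}$, then
\begin{gather}
\frac{\Pi_i(a)}{\mu_i}\sum_{(\f d,a)=1}\frac{\lambda_i(\f d)}{\Nm\f d}=1+O(L^{-1/6}),\label{h1}\\
\sum_{\xi\in\ell_i(\s B)}(T_{i,a}-F_i)(\xi)\ll B^{d_i}L^{-1/6}.\label{h2}
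\end{gather}
\end{lemma}

\begin{proof}
In dimension $\frac12$, with level $D$ and sifting limit $D^{1/u}$, $1\le u\le2$, the main term of Rosser's upper bound is at most
\[
\frac{2}{\Gamma(\frac12)}\Big(\frac{e^\gamma}{u}\Big)^{1/2}+O((\log D)^{-1/6})
\]
times the product of the local densities; see \cite{Iw} and \cite[Ch.~11 and 14]{FI}. Omitting the primes dividing $a$ preserves the dimension condition. Taking $u=2$ and using \eqref{mert}, we find that the left side $S$ of \eqref{h1} is at most $1+O(L^{-1/6})$.

Now average over the ideals with $\chi_i=1$ and norm at most $CB^{d_i}$, where $C$ is a large constant. Counting ideals shows that $T_{i,a}$ has mean $S+O(La^2(D_i/B^{d_i})^{1/2})=S+O(1/L)$. By \eqref{landau}, $F_i$ has mean $1+O(1/L)$. Since $T_{i,a}\ge F_i$, we obtain \eqref{h1}, and $T_{i,a}-F_i$ has mean $O(L^{-1/6})$. This gives \eqref{h2}, because the cell is even and each ideal arises from $O(1)$ elements of $\ell_i(\s B)$.
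\end{proof}

\subsection{Majorants}
Let $z_1=\exp(L^{1/2})$ and $R=B^\eta$, where $\eta>0$ is fixed and small in terms of $k$. Let $\lambda_i'$ be upper bound sieve weights of level $R$ for the inert primes of degree one with norm in $[z_1,R^{1/2})$. Let $\s P_i$ be the set of inert primes lying above rational primes $p<z_1$. Define
\[
\nu_i(\xi):=\frac{\one(\f p\nmid\xi\text{ for all }\f p\in\s P_i)}{\kappa_i}\sum_{\f d\mid\xi}\lambda_i'(\f d),\qquad
\kappa_i:=\prod_{\f p\in\s P_i}\Big(1-\frac1{\Nm\f p}\Big)\sum_{\f d}\frac{\lambda_i'(\f d)}{\Nm\f d}.
\]
Then $\nu_i\ge0$ and $\kappa_i\asymp L^{-1/2}$, so that $F_i\ll\nu_i$.

\begin{lemma}\label{lfc}
Let $a$ be admissible and let $r,t$ be bounded in terms of $k$. Let $\psi_j:\Z^r\to\s O_{K_{i(j)}}$, $1\le j\le t$, be affine maps whose linear parts are divisible by $a$. Suppose that for every $p\nmid a$ each condition $\f p\mid\psi_j(h)$, with $\f p\mid p$, has density $1/\Nm\f p$ in $\F_p^r$, and that any two of these conditions hold together with density at most $p^{-2}$. If $N\ge B^{1/2}$ and $\s K\subset[-N,N]^r$ is convex of volume $\gg N^r$, then
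\[
\E_{h\in\s K\cap\Z^r}\prod_j\nu_{i(j)}(\psi_j(h))=(1+o(1))\prod_j\theta_{i(j),a}(\psi_j(0)),
\]
uniformly in $a$ and the $\psi_j$.
\end{lemma}

\begin{proof}
The primes dividing $a$ are less than $z_1$, and the conditions at these primes do not depend on $h$. So we may assume that the right side is non-zero. Expand the sums over $\f d_1,\dots,\f d_t$. The conditions $\f d_j\mid\psi_j(h)$ define a set of classes to a modulus at most $R^t$, of density $\rho(\f d_1,\dots,\f d_t)$ say. Sift this set by the primes $p<z_1$ with $p\nmid a$, using the fundamental lemma with level $R$. The proportion of $\s K$ that survives is
\[
\rho(\f d_1,\dots,\f d_t)\big(1+O(e^{-\eta L^{1/2}})\big)\prod_{p<z_1,\ p\nmid a}\beta_p+O(R^{t+2}/N),
\]
where, by hypothesis,
\[
\beta_p=(1+O(p^{-2}))\prod_j\prod_{\f p\mid p,\ \f p\in\s P_{i(j)}}\Big(1-\frac1{\Nm\f p}\Big).
\]
All these $p$ exceed $y$, so the factors $1+O(p^{-2})$ have product $1+o(1)$.

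The sum of $\rho$ over all tuples is $L^{O(1)}$, so both error terms are negligible. If $\prod\Nm\f d_j$ is squarefree then $\rho=1/\prod\Nm\f d_j$. In any other tuple some $p\ge z_1$ carries two conditions, so the sum of $\rho+1/\prod\Nm\f d_j$ over such tuples is $O(L^{O(1)}/z_1)$. The sum over the $\f d_j$ therefore factorises up to a negligible error, and division by $\prod\kappa_{i(j)}$ gives the result.
\end{proof}

\subsection{Uniformity in progressions}
We use the inverse theorem of Green, Tao and Ziegler \cite{GTZ} in the relative form of Dodos and Kanellopoulos \cite[\S5]{DK}. Let $N'\in[20N,40N]$ be prime and let $\nu\ge0$ satisfy $\|\nu-1\|_{U^{2s}(\Z/N'\Z)}=o(1)$. Let $u:[N]\to\R$ satisfy $|u|\ll\nu$. Then $\|u\|_{U^s[N]}=o(1)$, provided that
\begin{equation}\label{nil}
\E_{h\in[N]}\,u(h)\Phi(g(h)\Gamma)=o(1)
\end{equation}
for each fixed nilmanifold $G/\Gamma$, uniformly over polynomial sequences $g$ and functions $\Phi$ of bounded Lipschitz norm. Put $Z=\lfloor B\exp(-L^{1/3})\rfloor$.

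\begin{proposition}\label{unif}
Let $1\le i\le k$, $2\le s\le2k$ and $N\asymp Z$, and let $a$ be admissible. Suppose that $b\in\Z$ satisfies $\theta_{i,a}(b)\ne0$ and
\begin{equation}\label{good}
\E_{h\in[N]}(T_{i,a}-F_i)(b+a^2h)\le L^{-1/12}.
\end{equation}
Then $u(h):=\Pi_i(a)F_i(b+a^2h)-1$ satisfies $\|u\|_{U^s[N]}=o(1)$, uniformly in $a$ and $b$.
\end{proposition}

\begin{proof}
Take $\nu(h)=\frac12(1+\Pi_i(a)\nu_i(b+a^2h))$ on $[N]$, and $\nu=1$ elsewhere. Lemma~\ref{lfc} gives $\|\nu-1\|_{U^{2s}}=o(1)$. By \eqref{good} it suffices to prove \eqref{nil} with $u$ replaced by $t-1$, where
\[
t(h):=\Pi_i(a)T_{i,a}(b+a^2h)=\frac{\Pi_i(a)}{\mu_i}\sum_{d\le D_i,\ (d,a)=1}\lambda_i(d)\,\one(h\equiv r_d\bmod d)
\]
for certain residues $r_d$. Note that $t\ge0$ and $D_i/N\ll\exp(-\frac12L^{1/2})$.

We apply the factorisation theorem \cite[Th.~1.19]{GT2} in the way worked out in \cite[\S2]{GT3}. Given $A$, it provides $M$ with $L\le M\le L^{O_A(1)}$, an integer $q\le M$, and a partition of $[N]$ into intervals $J$ of length $\asymp N/M^2$. On each of the $O(M^3)$ progressions $\s P$ formed by a class modulo $q$ in some $J$, we have
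\[
\Phi(g(h)\Gamma)=c_{\s P}+\Phi'(g'(h)\Gamma')+O(1/M).
\]
Here $c_{\s P}$ and $\Phi'$ are bounded. The nilmanifold $G'/\Gamma'$ has bounded dimension and degree and an $M^{O(1)}$-rational Mal'cev basis. The function $\Phi'$ has mean zero and Lipschitz norm $M^{O(1)}$. The sequence $(g'(h)\Gamma')_{h\in[N]}$ is totally $M^{-A}$-equidistributed. The exponents $O(1)$, here and below, do not depend on $A$.

By \eqref{h1}, $t$ has mean $1+o(1)$ on each $J$, so the term $O(1/M)$ is harmless. Consider next a class modulo $q$ on which $b+a^2h$ is divisible by no inert prime factor of $q$. Only $d$ coprime to $q$ contribute on this class. By \eqref{h1} with $aq$ in place of $a$, the mean of $t$ on $\s P$ is $(1+o(1))\Pi_i(a)/\Pi_i(aq)$. Since $\sum_{p\mid q,\,p\nmid a}1/p\le(\log q)/y=o(1)$, this mean is $1+o(1)$, and such classes form a proportion $1-o(1)$ of all classes. As $t\ge0$, the remaining classes carry a proportion $o(1)$ of the mass of $t+1$. Hence the constants $c_{\s P}$ contribute $o(1)$.

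It remains to show that for each $\s P$,
\[
\sum_{d\le D_i,\ (d,a)=1}\Big|\sum_{h\in\s P,\ h\equiv r_d\bmod d}\Phi'(g'(h)\Gamma')\Big|\le NM^{-5}.
\]
We adapt the Type I argument of \cite[\S3]{GT3} to arbitrary residues; compare Shao \cite{Sh}. Suppose that the bound fails. Then there are $E\le qD_i$ and at least $EM^{-O(1)}$ integers $e\in[E,2E]$, of the form $\operatorname{lcm}(d,q)$, with the following property. For some $0\le r'_e<e$, the sequence $m\mapsto g'(r_e'+em)\Gamma'$ fails to be $M^{-O(1)}$-equidistributed on an initial interval of length at least $M^{-O(1)}N/E$.

Apply \cite[Th.~2.9]{GT2}, \cite[Lem.~3.2]{GT3} and the pigeonhole principle. They give a single non-trivial horizontal character $\psi$ of size $M^{O(1)}$ such that, for at least $EM^{-O(1)}$ of these $e$ and every $j\ge1$, the coefficient of $m^j$ in $\psi(g'(r_e'+em))$ is within $M^{O(1)}(E/N)^j$ of an integer.

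Write $\psi(g'(h))=\sum\alpha_jh^j$. We show by downward induction that $\|\alpha_j\|\le M^{O(1)}N^{-j}$ for all $j\ge1$, after multiplying $\psi$ by a positive integer of size $M^{O(1)}$. Suppose that this holds for all $l>j$. The term of degree $l$ contributes $\binom lj\alpha_l(r_e')^{l-j}e^j$ to the coefficient of $m^j$, and this is within $M^{O(1)}(E/N)^l$ of an integer. Hence $\|\alpha_je^j\|\le M^{O(1)}(E/N)^j$ for at least $EM^{-O(1)}$ values of $e$. As $E/N$ is smaller than any fixed power of $1/M$, \cite[Lem.~3.3 and 3.4]{GT3} give $\|q'\alpha_j\|\le M^{O(1)}N^{-j}$ for some $1\le q'\le M^{O(1)}$. This completes the induction. Thus $\psi\circ g'$ is almost constant on an interval of length $NM^{-O(1)}$, which contradicts total equidistribution when $A$ is large.
\end{proof}

\subsection{Linear forms with large coefficients}

\begin{proposition}\label{count}
Let $2\le m\le2k$ and $B\exp(-L^{1/8})\le Y\ll B$. Let $M_1,\dots,M_m$ be pairwise non-proportional integral binary linear forms, each with bounded content and with largest coefficient of size $\asymp B/Y$. Let $\s Y$ be the set of $x\equiv x_0\bmod W$ in a convex set $\s K\subset[-Y,Y]^2$. Suppose that $M_j(\s Y)\subset\ell_{i(j)}(\s B)$ for certain indices $1\le i(j)\le k$. Then, uniformly for $G_j\in\{F_{i(j)},F^\sharp_{i(j)}\}$ and $\upsilon:(\Z/W_1\Z)^2\to[0,1]$,
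\[
\sum_{x\in\s Y}\upsilon(x)\nu_0(x)\prod_jG_j(M_j(x))=(1+o(1))\sum_{x\in\s Y}\upsilon(x)F_0^\sharp(x)\prod_jF^\sharp_{i(j)}(M_j(x))+o(Y^2).
\]
\end{proposition}

\begin{proof}
If $M_j=b_js+c_jt$, put $v_j^0=(c_j,-b_j)$. The integer
\[
a:=W_1\prod_{j<l}|M_j(v_l^0)|\prod_j|\Delta_0(v_j^0)|
\]
is admissible. By \eqref{adm}, the functions $\theta_{i(j),a}\circ M_j$ and $\theta_{0,a}$ are at most $1+o(1)$ times their counterparts with $F^\sharp$, which are $L^{o(1)}$. They are asymptotically equal to these counterparts outside a set of $O(Y^2L^{-1/10})$ points. So it suffices to replace each $F_{i(j)}$ by $\theta_{i(j),a}$, one at a time, and finally $\nu_0$ by $\theta_{0,a}$. We describe the replacement for $j=1$, writing $i=i(1)$. Each of the other $G_j$ is then $F_{i(j)}$ or has period $a$. We must estimate the sum over $\s Y$ of
\[
\Psi(x):=\upsilon(x)\nu_0(x)(F_i-\theta_{i,a})(M_1(x))\prod_{j\ge2}G_j(M_j(x)).
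\]

Put $v_1=av_1^0$ and $v_j=a^2v_j^0/M_1(v_j^0)$ for $j\ge2$. These vectors lie in $a\Z^2$ and satisfy $Z|v_j|\le Y/L^2$. For $h\in[Z]^m$ let $x(h)=x+\sum h_jv_j$. Then $M_j(x(h))$ does not depend on $h_j$, and
\[
M_1(x(h))=M_1(x)+a^2(h_2+\dots+h_m).
\]
Our sum equals $\sum_{x\equiv x_0\bmod W}\E_h(\one_{\s Y}\Psi)(x(h))$.

We shall apply Lemma~\ref{lfc} to subfamilies of the distinct maps among $M_j(x(h^\omega))$ and $\ell_0(x(h^\omega))$. Here $h^0,h^1\in[Z]^m$ and $h^\omega=(h_1^{\omega_1},\dots,h_m^{\omega_m})$ for $\omega\in\{0,1\}^m$. Its hypothesis holds for the following reasons. Distinct maps involve distinct non-empty sets of variables. Every coefficient that occurs is a unit at all primes not dividing $a$. Finally, $h\mapsto\ell_0(x(h))$ maps onto $\s O_{K_0}/p$ for $p\nmid a$, because $v_1$ and $v_2$ span $\F_p^2$.

Put $N=(m-1)Z$. Call $x$ \emph{bad} if it is within $Y/L$ of the boundary of $\s K$, or if it lies in $\s Y$ and \eqref{good} fails for $b=M_1(x)$. For $x\in\s Y$ away from the boundary and $h\in[N]$ we have $M_1(x)+a^2h=M_1(x+hv_2)$ with $x+hv_2\in\s Y$. The form $M_1$ takes each value $O(Y^2/B)$ times on $\s Y$. So \eqref{h2} shows that there are $O(Y^2L^{-1/12})$ bad points. By Lemma~\ref{lfc} each contributes at most $L^{o(1)}$, which is acceptable.

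Let $x\in\s Y$ be a point that is not bad. We claim that
\begin{equation}\label{loc}
\E_h\Psi(x(h))=o(1)\,\upsilon(x)F_0^\sharp(x)\prod_jF^\sharp_{i(j)}(M_j(x)).
\end{equation}
The factors of period $a$ are constant in $h$, and we take them out. If the $\theta$-function belonging to one of the other factors vanishes at $x$, then that factor vanishes for all $h$. Otherwise put $\tilde\nu_0=\Pi_0(a)\nu_0$ and $\tilde\nu_j=\Pi_{i(j)}(a)\nu_{i(j)}\circ M_j$, except that $\tilde\nu_j=1$ for the factors taken out. We must show that
\[
\Xi:=\E_h\,\tilde\nu_0(x(h))\,u(h_2+\dots+h_m)\prod_{j\ge2}\tilde G_j(h)=o(1),
\]
where $u$ is as in Proposition~\ref{unif}, and $\tilde G_j(h)\ll\tilde\nu_j(x(h))$ is independent of $h_j$.

As in \cite[App.~B and C]{GT1}, apply Cauchy's inequality to duplicate $h_2,\dots,h_m$ in turn. At step $j$ we remove the copies of $\tilde G_j$ and use the corresponding copies of $\tilde\nu_j$ as a weight; this weight has mean $1+o(1)$. With $\omega=(\omega_2,\dots,\omega_m)$ we obtain
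\[
|\Xi|^{2^{m-1}}\ll\E_{h^0,h^1\in[Z]^{m-1}}\,\s W(h^0,h^1)\prod_\omega u(h_2^{\omega_2}+\dots+h_m^{\omega_m}),
\]
where
\[
\s W:=\E_{h_1}\prod_\omega\tilde\nu_0(x(h_1,h^\omega))\prod_{j\ge2}\ \prod_{\omega:\,\omega_j=0}\tilde\nu_j(x(h_1,h^\omega)).
\]
Expanding the square and using Lemma~\ref{lfc} gives
\[
\E\,(\s W-1)^2\prod_\omega\big(1+\tilde\nu_1(x(0,h^\omega))\big)=o(1).
\]
Since $u\ll1+\tilde\nu_1$, another application of Cauchy's inequality lets us replace $\s W$ by $1$. The remaining average is $O(\|u\|_{U^{m-1}[N]}^{2^{m-1}})$. This is clear for $m=2$. For $m\ge3$ we extend $u$ by zero and extend the ranges of the variables to $\Z/N'\Z$ one at a time, by positivity. Proposition~\ref{unif} now gives \eqref{loc}.

When only $\nu_0$ is left, the same averaging over $h$ and Lemma~\ref{lfc} replace it by $(1+o(1))\theta_{0,a}$.
\end{proof}

\section{Employing K\'atai's method}\label{quad}

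Define
\[
G(x):=\one_{\s B}(x)\Big(\prod_{j=1}^kF_j(\ell_j(x))-\prod_{j=1}^kF_j^\sharp(\ell_j(x))\Big),\qquad
\f S:=\E_{x\bmod W_1}F_0^\sharp(x)\prod_{j=1}^kF_j^\sharp(\ell_j(x)).
\]
By Lemma~\ref{detect} we have $\f S=\prod_{w<p\le y}(1+O(p^{-2}))\ll1$.

\begin{proposition}\label{katai}
We have $\sum_xF_0(x)G(x)=o(B^2)$.
\end{proposition}

\begin{proof}
We may assume that $k\ge1$. If there is no quadratic point then $k\ge2$, since $\prod\delta_j$ is a square by Faddeev reciprocity. The result then follows from Proposition~\ref{count} with $M_j=\ell_j$. From now on assume that there is a quadratic point.

\emph{Step 1: auxiliary primes.} Let $W'=W[\s O_{K_0}:\ell_0(\Z^2)]$. Consider the rational primes that split completely both in $K_0(\sqrt{\delta_0})$ and in the ray class field of $K_0$ modulo $W'$. Let $\s Q_P$ be the set of such primes in $(P,2P]$, and let $\s Q$ be the union of the $\s Q_P$ over the powers of two with $\exp(L^{1/10})\le P\le\exp(L^{1/8})$. By Chebotarev's theorem, $\#\s Q_P\gg P/\log P$ and $E:=\sum_{p\in\s Q}1/p\to\infty$.

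For each $p\in\s Q$ choose a prime $\f p\mid p$ of $K_0$ and a generator $\varpi_p\equiv1\bmod W'$ of $\f p$ whose conjugates have size $\asymp\sqrt p$. There is an integer matrix $A_p\equiv\mathrm{Id}\bmod W$ with $\ell_0(A_px)=\varpi_p\ell_0(x)$. Its singular values are $\asymp\sqrt p$, and comparing indices shows that $A_p\Z^2=\{x:\f p\mid\ell_0(x)\}$. As $\f p$ is not inert, $F_0$ and $F_0^\sharp$ are invariant under $A_p$.

The form $\ell_j\circ A_p$ is non-zero modulo $p$ by Lemma~\ref{detect}, so its content is bounded. If $p\ne p'$, then the $2k$ forms $\ell_j\circ A_p$ and $\ell_j\circ A_{p'}$ are pairwise non-proportional. For otherwise $\varpi_p/\varpi_{p'}$ would lie in one of finitely many fixed cosets of $\Q^*$ in $K_0^*$, whereas it has different valuations at the two primes above $p$.

\emph{Step 2: a Tur\'an--Kubilius inequality.} Let $\omega(x)=\#\{p\in\s Q:\f p\mid\ell_0(x)\}$. We claim that
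\begin{equation}\label{tk}
\sum_xF_0(x)|G(x)|\,|\omega(x)-E|\ll B^2E^{1/2}.
\end{equation}
Consider either of the functions $F_0\prod F_j\circ\ell_j$ and $F_0\prod F_j^\sharp\circ\ell_j$, and let $\s N\le L^{O(1)}$ be its non-zero value. It vanishes whenever $x\bmod p$ lies in a certain union $S_p$ of $O(1)$ proper subspaces of $\F_p^2$, and $\s N\prod_{p<B}(1-\#S_p/p^2)\ll1$. An upper bound sieve therefore gives a majorant
\[
\Lambda(x)=\s N\sum_{d\le B^{1/10}}\lambda_d\prod_{p\mid d}\one(x\in S_p),\qquad|\lambda_d|\le1,
\]
whose mean on $[-B,B]^2$ is $O(1)$.

Write $\omega-E=\sum_{p\in\s Q}X_p$ with $X_p=\one(\f p\mid\ell_0(x))-1/p$. The line $\f p\mid\ell_0(x)$ meets $S_p$ at most in the origin, so $\one_{S_p}|X_p|$ has mean $O(p^{-2})$. All moduli occurring in $\Lambda(\omega-E)^2$ are less than $B^{1/5}$. By the Chinese remainder theorem,
\[
\E\,\Lambda(\omega-E)^2=(\E\Lambda)\sum_{p\in\s Q}\frac1p\Big(1-\frac1p\Big)+O\Big(L^{O(1)}\sum_{p\in\s Q}\frac1{p^2}\Big)+o(1)\ll E .
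\]
Now \eqref{tk} follows from Cauchy's inequality. Consequently
\[
\sum_xF_0(x)G(x)=\frac1E\sum_{p\in\s Q}\sum_xF_0(x)G(A_px)+o(B^2).
\]

\emph{Step 3: Cauchy's inequality.} Fix $P$, and choose $Y\asymp B/\sqrt P$ so that each $G\circ A_p$ with $p\in\s Q_P$ is supported in $[-Y,Y]^2$. All sums over $x$ in this step are over that square. It suffices to show, uniformly in $P$, that
\[
S:=\sum_xF_0(x)\,\E_{p\in\s Q_P}G(A_px)=o(Y^2).
\]
Put $\Theta(x)=\E_{p\in\s Q_P}\prod_jF_j^\sharp(\ell_j(A_px))$, which has period $W_1$. Since $F_0\ll\nu_0$, we have
\[
S^2\ll\Big(\sum_x\nu_0(x)(1+\Theta(x))\Big)\ \E_{p,p'\in\s Q_P}\sum_x\frac{\nu_0(x)}{1+\Theta(x)}G(A_px)G(A_{p'}x).
\]
Each $A_p$ permutes the classes modulo $W_1$ and preserves $F_0^\sharp$, so $F_0^\sharp\Theta$ has mean $\f S\ll1$. Lemma~\ref{lfc}, applied on each class modulo $W_1$, shows that the first factor is $O(Y^2)$.

In the second factor the terms $p=p'$ contribute $O(Y^2L^{O(1)}/\#\s Q_P)=o(Y^2)$. For $p\ne p'$, expand $G(A_px)G(A_{p'}x)$ into four products. To each we apply Proposition~\ref{count} with the $2k$ forms of Step~1, with $\upsilon=1/(1+\Theta)$, and with $\s K=A_p^{-1}(B\s R)\cap A_{p'}^{-1}(B\s R)$. The four main terms cancel. Averaging the errors over $p$ and $p'$ gives
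\[
o(1)\sum_xF_0^\sharp(x)\frac{\Theta(x)^2}{1+\Theta(x)}+o(Y^2)=o(Y^2),
\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mean} in case {\rm(b)}]
We first show that
\begin{equation}\label{last}
\sum_{x\in\s B}F_0(x)\prod_{j=1}^kF_j^\sharp(\ell_j(x))=\frac{B^2\vol(\s R)}{W^2}\,\f S+o(B^2).
\end{equation}
If there is no quadratic point, this follows from periodicity. Otherwise \eqref{h2} allows us to replace $F_0$ by $T_{0,W_1}$ at a cost of $O(B^2L^{-1/6+o(1)})$. For $\f d$ coprime to $W_1$, the condition $\f d\mid\ell_0(x)$ defines a lattice of index $\Nm\f d$ whose non-zero vectors have length $\gg\Nm\f d^{1/2}$. In each class modulo $W_1$ it therefore has
\[
\frac{B^2\vol(\s R)}{W_1^2\,\Nm\f d}+O\Big(\frac B{\Nm\f d^{1/2}}\Big)
\]
points of $B\s R$. The errors add up to $O(LW_1^2BD_0^{1/2})=o(B^2)$, and \eqref{h1} gives \eqref{last}.

For $p>w$ let $\tau_p'$ be the proportion of $x\in\F_p^2$ such that no $\ell_i(x)$ is divisible by an inert prime above $p$. Put $\tau_p'=1$ for $p\le w$. Then $\f S=\prod_{p\le y}\tau_p'/\prod_i\Pi_i(W_1)$, and $\Pi_i(W_1)\sim C_i\prod_{p\le y}(1-1/p)^{1/2}$ by \eqref{mert}. Multiplying \eqref{last} by $\prod\mu_i$ and using Proposition~\ref{katai}, we obtain the formula of Theorem~\ref{mean} without the condition that $x$ is primitive, and with $\tau_p'$ in place of $\tau_p$.

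Call $p>w$ \emph{free} if no $K_i$ has an inert prime above it. Then $\tau_p=\tau_p'(1-p^{-2})$ for free $p$, and $\tau_p=\tau_p'$ for all other $p$. We detect primitivity by summing $\mu(e)$ over $e\mid x$. Only products $e$ of free primes contribute. For these, the substitution $x=ex'$ gives the same sum over an even cell, with $B/e$ in place of $B$, and only finitely many cells arise. The terms with $e>B^{1/2}$ contribute $O(B^{3/2})$. For the others we use dominated convergence, which produces the factor $\prod_{p\ \rm free}(1-p^{-2})$. This proves Theorem~\ref{mean}, and with it Theorem~\ref{main}.
\end{proof}

\end{document}
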